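\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}

\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem{eje}[teo]{Example}
\newtheorem{que}[teo]{Question}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\cen}{C}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fit}{F}

\title{On large subgroups of bounded class in finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a finite $p$-group and let $k \in \N$. Gonz\'alez-S\'anchez
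and Klopsch, extending a result of Thompson, showed that $G$ has a
subgroup of class at most $k$ and index at most $|\gamma_k(G)|$. We
prove that, for every $\eps \in (0,1]$, the group $G$ has a
characteristic subgroup of class at most $(2k/\eps)^C$ and index at most
$|\gamma_k(G)|^\eps$, where $C$ is an absolute constant. In particular,
every finite $p$-group has a characteristic subgroup of order at least
$|G|^{1-\eps}$ whose class is bounded in terms of $\eps$ alone. The
bound on the class is best possible apart from the value of $C$. We give
applications to the equation $x^{p^i}=1$ and to finite soluble groups.
\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $G$ be a finite $p$-group.
Thompson~\cite{Th69} showed that an abelian section of $G$ of the
largest possible order can be found as the abelianisation of a subgroup
of class at most $2$. Gonz\'alez-S\'anchez and Klopsch~\cite{GK11}
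placed this fact in the setting of an arbitrary word $w$. They studied
the \emph{$w$-breadth} $\br_w(G) = \max_{H \leq G} |H:w(H)|$ and the
\emph{$w$-maximal} groups, in which no proper subgroup attains this
maximum. One of their applications \cite[Proposition~3.7]{GK11} is that,
for every $k \in \N$,
\begin{equation}\label{eq:GK}
  \text{$G$ has a subgroup of class at most $k$ and index at most
  $|\gamma_k(G)|$.}
\end{equation}

These results leave open how much of $G$ can be captured by a subgroup
of small class. Abelian subgroups capture very little:
Ol'shanskii~\cite{Ol78} constructed groups of order $p^n$ in which they
all have order at most $p^{\sqrt{8n}}$. Pyber~\cite{Py97} asked whether
$G$ always has an abelian section, and hence a subgroup of class at most
$2$, of order at least $|G|^\kappa$ for a fixed $\kappa>0$. This is
Problem~14.76 in~\cite{Kou}; it was raised again in~\cite{Sa22}
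and~\cite{ES25}. The derived series provides an exponent of order
$1/\log\log|G|$, and Sabatini~\cite{Sa22} extended this bound to all
finite groups.

Our purpose is to show that a subgroup of bounded class captures
\emph{almost all} of $G$, on the logarithmic scale. More generally, the
index in~\eqref{eq:GK} can be replaced by an arbitrarily small power of
itself. The main result, Theorem~\ref{thm:main}, provides an absolute
constant $C$ such that, for all $k \in \N$ and $\eps \in (0,1]$,
\begin{quote}
  \emph{every finite nilpotent group $G$ has a characteristic subgroup
  of class at most $(2k/\eps)^C$ and index at most
  $|\gamma_k(G)|^\eps$.}
\end{quote}
For $k=1$ the subgroup has order at least $|G|^{1-\eps}$. For $k \geq 2$
the bound on the index does not involve $|G|$ at all. There is no
dependence on the prime, the exponent or the number of generators.

The proof studies filtrations which minimise a convex function. The use
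of convexity to single out a canonical filtration is borrowed from
Kempf~\cite{Ke78}; a related device in finite groups is the measuring
argument of Chermak and Delgado~\cite{CD89}. The other main tool is the
commutator pairing of Thompson, which also underlies~\cite{GK11}.

\medskip

The paper is arranged as follows. In Section~\ref{sec:weight} we
introduce weightings and use them to pass from arbitrary subgroups to
characteristic ones. Section~\ref{sec:modules} contains the results on
modules that we need. In Section~\ref{sec:bounded} we obtain the case
$k=1$ of the main result with an unspecified bound on the class; one
step, Theorem~\ref{thm:section}, is a positive answer to Pyber's
question. The polynomial bound and the passage from $|G|$ to
$|\gamma_k(G)|$ require a different argument, which takes place in the
graded Lie ring of an optimal weighting. It is given in
Section~\ref{sec:main}, together with an example showing that the class
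must grow at least linearly in $k$ and in $1/\eps$. In
Section~\ref{sec:appl} we bound $|G:G^{p^i}|$ in terms of the number of
solutions of $x^{p^i}=1$, and we prove analogues of~\eqref{eq:GK} and of
the main result for the derived series.

\medskip

\noindent \textit{Notation:} All groups are finite. For $p$-groups
$Y \leq X$ we put $\dim X = \log_p |X|$, and we call
$\dim X/Y = \log_p |X:Y|$ the codimension of $Y$. We write
$a(G) = \log_p \br_{[x,y]}(G)$ for the largest dimension of an abelian
section of $G$. Thus a section of derived length $r$ has dimension at
most $r\,a(G)$. Modules are finite abelian $p$-groups, written
additively and acted upon from the right. The augmentation ideal of
$\Z K$ is $\Delta_K$, and the \emph{length} of $K$ on a module $M$ is
the least $\ell$ with $M\Delta_K^\ell = 0$. We use that
$x-1 \in \Delta_K^j$ for $x \in \gamma_j(K)$. In particular, a group
which acts faithfully with length at most $\ell$, where $\ell \geq 1$,
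has class less than $\ell$.

\section{Weightings and characteristic subgroups}\label{sec:weight}

Throughout this section, let $G$ be a $p$-group of dimension $n$.

\begin{dfn}
  A \emph{weighting} of a subgroup $H \leq G$ is a function
  $\omega \colon H \to [0,\infty]$, taking the value $\infty$ precisely
  at $1$, such that for all $x,y \in H$,
  \[
  \omega(xy^{-1}) \geq \min\{\omega(x),\omega(y)\}
  \quad\text{and}\quad \omega([x,y]) \geq \omega(x)+\omega(y).
  \]
\end{dfn}

The sets $H_t = \{x \mid \omega(x) \geq t\}$ and
$H_{t+} = \{x \mid \omega(x) > t\}$ are normal subgroups of $H$. The
\emph{weights} $t_1,\ldots,t_n$ of $\omega$ are obtained by listing each
$t \geq 0$ with multiplicity $\dim H_t/H_{t+}$ and adding $\dim G/H$
zeros. The largest weight is the \emph{height}. An example is the
\emph{lower central weighting} $x \mapsto \sup\{j \mid x \in \gamma_j(H)\}$,
whose height is the class of $H$.

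\begin{pro}\label{pro:convex}
  Let $h \geq 0$, and let $\chi$ be a continuous, convex, non-increasing
  function on $[0,\infty)$. The minimum of $\sum_i \chi(t_i)$ over all
  weightings of height at most $h$ of all subgroups of $G$ is attained
  by an $\Aut(G)$-invariant weighting of $G$ itself.
\end{pro}

\begin{proof}
  First consider only weightings of $G$ itself. For each of them there
  is a chief series $1 = A_0 < \ldots < A_n = G$ such that the weighting
  has the constant value $t_i$ on $A_i \setminus A_{i-1}$, where
  $t_1 \geq \ldots \geq t_n$. For a fixed series the admissible vectors
  $(t_i) \in [0,h]^n$ form a closed set. Hence we can choose $\omega$ to
  minimise $\sum \chi(t_i)$ and, subject to this, $\sum e^{-t_i}$. We
  claim that $\omega$ is unique.

  Let $\tilde\omega$ be another choice, with subgroups $\tilde G_t$,
  series $(\tilde A_j)$ and weights $\tilde t_j$. The normal subgroups
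  \[
  K_t = \prod_{r+s \geq 2t} (G_r \cap \tilde G_s)
  \]
  satisfy $K_0 = G$, $[K_s,K_t] \leq K_{s+t}$ and $K_t = 1$ for $t>h$.
  In the product it suffices to let $r$ and $s$ run over the weights of
  $\omega$ and $\tilde\omega$. So the $K_t$ come from a weighting of
  height at most $h$.

  Let $\pi(i)$ be the least $j$ with
  $A_i \cap \tilde A_j \not\leq A_{i-1}$. Since $\tilde A_j$ covers
  exactly $j$ of the factors $A_i/A_{i-1}$, the map $\pi$ is a
  permutation. The group $K_t$ covers $A_i/A_{i-1}$ whenever
  $t_i + \tilde t_{\pi(i)} \geq 2t$. Hence the new weights, suitably
  ordered, are at least $(t_i + \tilde t_{\pi(i)})/2$. Convexity of
  $\chi$ and strict convexity of $e^{-t}$ now force
  $t_i = \tilde t_{\pi(i)}$ for all $i$. Then $G_t \cap \tilde G_t$
  covers every factor $A_i/A_{i-1}$ of $G_t$, so that
  $G_t \leq \tilde G_t$. By symmetry $\omega = \tilde\omega$. In
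  particular, $\omega$ is $\Aut(G)$-invariant.

  Now let $H \trianglelefteq H^* \leq G$. By the first part, the minimum
  for $H$ is attained by an $\Aut(H)$-invariant weighting. Extending it
  by zero gives a weighting of $H^*$ with the same weights. As every
  subgroup of $G$ is subnormal, the result follows.
\end{proof}

Khukhro and Makarenko~\cite{KM07} showed how to replace a subgroup of
class $c$ by a characteristic one of class at most $c$ and bounded
index. In part~(a) below the class is allowed to grow, and in return the
codimension hardly changes.

\begin{cor}\label{cor:char}
  \begin{enumerate}
  \item[\textup{(a)}] Let $0<\eta<1$. If $G$ has a subgroup of class at
    most $c$ and codimension $m$, then it has a characteristic subgroup
    of class at most $c/\eta$ and codimension at most $m/(1-\eta)$.
  \item[\textup{(b)}] The group $G$ has a characteristic subgroup of
    class at most $8$ and dimension at least $a(G)/2$.
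  \end{enumerate}
\end{cor}

\begin{proof}
  We use Proposition~\ref{pro:convex} with $\chi(t) = \max\{1-t,0\}$ and
  compare with lower central weightings.

  (a) There is an invariant weighting of height at most $c$ with
  $\sum \chi(t_i) \leq m$. Take the subgroup $G_\eta$.

  (b) By Thompson's result, $G$ has a subgroup of class at most $2$ and
  dimension at least $a = a(G)$. So there is an invariant weighting of
  height at most $2$ with $\sum \min\{t_i,1\} \geq a$. Since
  $G_{t/2}/G_t$ is abelian, at most $a$ weights lie in $[t/2,t)$. Hence
  the weights below $1/4$ have sum at most $a/2$, and
  $\dim G_{1/4} \geq a/2$. The class of $G_{1/4}$ is at most $8$.
\end{proof}

\section{Actions on modules}\label{sec:modules}

The first two lemmas are needed both for a $p$-group $K$ and for a Lie
ring $K$ of $p$-power order which is graded by positive real numbers. In
the second case modules are graded, `subgroup of $K$' means graded
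subring, and $M\Delta_K$ means $MK$. We give the proofs for groups. For
Lie rings one replaces each operator $x-1$ by $x$ and chooses all
subgroups to be graded.

The following lemma adapts Thompson's argument. For $c=1$ it is closely
related to the theorem of Halasi, Podoski, Pyber and Szab\'o~\cite{HPPS}
that a commutative algebra of $n \times n$ matrices contains a zero
algebra of codimension at most $n$.

\begin{lem}\label{lem:short}
  If $K$ has class at most $c$ and acts on $M$, then some subgroup of
  $K$ of codimension at most $\dim M$ has length at most $c+1$ on $M$.
\end{lem}

\begin{proof}
  Choose $H$ minimal among the subgroups of $K$ which maximise
  $\dim H - \dim M\Delta_H^c$. Then $\dim K/H \leq \dim M$. Put
  $\Delta = \Delta_H$ and assume that $M\Delta^{c+1} \neq 0$. Choose a
  subgroup $Q$ of index $p$ in $M\Delta^{c+1}$ containing
  $M\Delta^{c+2}$. The map
  \[
  M\Delta^c \times H \to M\Delta^{c+1}/Q, \quad (v,x) \mapsto v(x-1)+Q,
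  \]
  is bilinear and non-zero. So its radicals $V \leq M\Delta^c$ and
  $H_1 \leq H$ are proper subgroups of the same index.

  Let $v \in M$, $y_1,\ldots,y_j \in H_1$ and $z \in \gamma_{c+1-j}(H)$,
  where $1 \leq j \leq c$. Then, modulo $Q$,
  \[
  v(y_1-1)\cdots(y_j-1)(z-1) \equiv
  v(y_1-1)\cdots(y_{j-1}-1)([y_j,z]-1),
  \]
  because $v(y_1-1)\cdots(y_{j-1}-1)(z-1)(y_j-1) \in
  M\Delta^c(y_j-1) \subseteq Q$. Apply this for $j = c,\ldots,1$ in
  turn. As $\gamma_{c+1}(H)=1$, we obtain $M\Delta_{H_1}^c \subseteq V$.
  Thus $H_1$ also attains the maximum, a contradiction.
\end{proof}

\begin{lem}\label{lem:cheap}
  Let $c,D \in \N$ with $D \geq 4(c+1)$. If $K$ has class at most $c$
  and acts on $M$, then some subgroup of $K$ of codimension at most
  $32c(c+1)(\dim M)/D$ has length at most $D^c$ on $M$.
\end{lem}

\begin{proof}
  Let $Z$ be a central subgroup of $K$ of length at most $2N$ on $M$,
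  where $N \geq 4(c+1)$. Put $M_i = M\Delta_Z^i$ and $j = 8(c+1)$. Among
  the multiples $i$ of $j$ with $0 \leq i \leq N/2$ there is one with
  $\dim M_i/M_{i+j} \leq 2j(\dim M)/N$. By Lemma~\ref{lem:short}, some
  $H \leq K$ of codimension at most $2j(\dim M)/N$ satisfies
  $M_i\Delta_H^{c+1} \subseteq M_{i+j}$. Since $Z$ is central, this
  gives $M_{i+s}\Delta_H^{c+1} \subseteq M_{i+s+j}$ for all $s \geq 0$.
  Hence the length of $Z \cap H$ on $M$ is at most
  $i + (c+1)\lceil 2N/j \rceil \leq N$.

  Take for $Z$ the last non-trivial term of the lower central series of
  $K$, and use this step for $N = 2^eD,\ldots,2D,D$, with $e$ large. We
  obtain $H \leq K$ of codimension at most $32(c+1)(\dim M)/D$ such that
  $Y = Z \cap H$ has length at most $D$. The group $H/Y$ has smaller
  class than $K$ and acts on $\bigoplus_i M\Delta_Y^i/M\Delta_Y^{i+1}$,
  which has the same dimension as $M$. Repeat the argument with this
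  action. At most $c$ rounds are needed; the codimensions add and the
  lengths multiply.
\end{proof}

For the rest of this section we deal with groups only. The choice of a
map of maximal rank in the next proof goes back to Flanders~\cite{Fl62}.

\begin{lem}\label{lem:compress}
  Let the $p$-group $S$ act on $M$, and let $X \trianglelefteq S$ have
  derived length at most $r$. Suppose that $\dim M(x-1) \leq b$ for all
  $x \in X$. Then there are $S$-submodules $U \leq W \leq M$ with
  $W\Delta_X \subseteq U$ and $\dim M/W + \dim U \leq 4rb$.
\end{lem}

\begin{proof}
  It suffices to treat abelian $X$. Indeed, in general we apply this
  case to the last non-trivial term of the derived series of $X$ and
  continue with the module $W/U$.

  Given any $X$-submodules $W$ and $U$, let $d(x) \colon W \to M/U$ be
  induced by $x-1$. By the rank of a map we mean the dimension of its
  image. Choose $g \in X$ such that $d(g)$ has maximal rank $\rho$. Then
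  $W_1 = \ker d(g)$ and $U_1 = U + W(g-1)$ are $X$-submodules. Let
  $x \in X$, and let $\rho_1$ be the rank of the map $W_1 \to M/U_1$
  induced by $x-1$. The maps $d(x)$ and $d(g)-d(x) = d(gx^{-1})x$ have
  rank at most $\rho$. The sum of their images has dimension at least
  $\rho+\rho_1$, and the intersection contains $W_1d(x)$. Thus
  $\rho + 2\rho_1 \leq 2\rho$. So replacing $(W,U)$ by $(W_1,U_1)$ at
  least halves the maximal rank.

  Starting from $(M,0)$, we arrive at a subgroup $W \leq M$ with
  \[
  \phi(W) := \dim M/W + \dim W\Delta_X \leq 2(b + b/2 + \ldots) = 4b.
  \]
  For all subgroups $V,W \leq M$ we have
  $\phi(V+W) + \phi(V \cap W) \leq \phi(V) + \phi(W)$. Hence there is a
  unique largest subgroup $W$ minimising $\phi$. It is $S$-invariant,
  and we take $U = W\Delta_X$.
\end{proof}

We deduce a statement in the spirit of a theorem of
P.\,M.~Neumann~\cite{Ne89}, with a linear bound for groups of fixed
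class.

\begin{lem}\label{lem:breadth}
  Let $X$ be a $p$-group of class at most $c$ whose conjugacy classes
  have size at most $p^b$. Then $a(X) \geq \dim X - 4cb$.
\end{lem}

\begin{proof}
  We use induction on $c$, the case $c=1$ being clear. Put
  $Z = \gamma_c(X)$, and choose $H$ minimal among the subgroups
  containing $Z$ which maximise $\dim H/H'Z$. By induction applied to
  $X/Z$, we have $\dim X/H \leq 4(c-1)b$.

  Assume that $\gamma_3(H) \neq 1$, and choose $Q \geq \gamma_4(H)$ of
  index $p$ in $\gamma_3(H)$. The radicals $V \leq H'Z$ and $H_1 \leq H$
  of the commutator pairing $H'Z \times H \to \gamma_3(H)/Q$ are proper
  subgroups of the same index, and both contain $Z$. From
  $[H,H_1,H_1] \leq Q$ and the three subgroup lemma we get
  $H_1'Z \leq V$. This contradicts the choice of $H$. So $H$ has class
  at most $2$.

  Now $H/H'$ acts on $M = H/H' \oplus H'$ by
  $(vH',z)x = (vH',z[v,x])$, and $\dim M(x-1) \leq b$ for all $x$. Take
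  $W$ and $U$ from Lemma~\ref{lem:compress}, with $r=1$, and let
  $H_2/H'$ be the projection of $W$ to the first summand. Then
  $\dim H/H_2 \leq \dim M/W$ and $\dim H_2' \leq \dim U$. Hence
  $\dim H_2/H_2' \geq \dim H - 4b$.
\end{proof}

\section{Large subgroups of bounded class}\label{sec:bounded}

We start by producing normal subgroups which act with bounded length.

\begin{lem}\label{lem:normal}
  There is an absolute constant $\ell \in \N$ with the following
  property. Let $a \in \N$, and let the $p$-group $S$ act on a module
  $M$ with $\dim M \leq a$. Suppose that $a(S/N) \geq a/2$ for every
  $N \trianglelefteq S$ with $\dim N < 4a$. Then $S$ has a normal
  subgroup of dimension $4a$ which has length at most $\ell$ on $M$.
\end{lem}

\begin{proof}
  Let $N \trianglelefteq S$ have dimension less than $4a$ and length at
  most $m$ on $M$. The group $S/N$ acts on
  $V = \bigoplus_i M\Delta_N^i/M\Delta_N^{i+1}$. By
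  Corollary~\ref{cor:char}(b), it has a normal subgroup $P$ of class at
  most $8$ and dimension at least $a/4$. By Lemma~\ref{lem:cheap}, some
  subgroup of $P$ of codimension at most $a/16$ has length at most $e$
  on $V$, where $e \geq 8$ is an absolute constant.

  Let $V^{(s)}$ be the direct sum of $s = a+1$ copies of $V$. Then
  $P \ltimes V^{(s)}$ has a subgroup of class at most $e$ and
  codimension at most $a/16$. By Corollary~\ref{cor:char}(a), it has a
  characteristic subgroup $Q$ of class at most $2e$ and codimension at
  most $a/8$. The group $Q \cap V^{(s)}$ is invariant under
  $\mathrm{GL}_s(\Z)$, so it equals $V_0^{(s)}$ for some $V_0 \leq V$.
  Its codimension is less than $s$, and so $V_0 = V$. Hence
  $Q = P_1 \ltimes V^{(s)}$, where $\dim P_1 \geq a/8$ and $P_1$ has
  length at most $2e$ on $V$. As $S/N$ acts on $P \ltimes V^{(s)}$ by
  automorphisms, $P_1$ is normal in $S/N$. Its preimage in $S$ has
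  length at most $2em$ on $M$.

  Starting from $N=1$, at most $32$ such steps give a normal subgroup of
  dimension at least $4a$ and length at most $\ell = (2e)^{32}$. It
  contains a normal subgroup of $S$ of dimension exactly $4a$.
\end{proof}

\begin{teo}\label{thm:section}
  There is an absolute constant $\kappa \in (0,1)$ such that
  $a(G) \geq \kappa \dim G$ for every $p$-group $G$. Hence $G$ has a
  subgroup of class at most $2$ and dimension at least $\kappa\dim G$.
\end{teo}

\begin{proof}
  With $\ell$ as in Lemma~\ref{lem:normal}, put
  \[
  \eta = \frac{1}{50\ell^2}, \qquad \zeta = \frac{\eta}{4\ell}, \qquad
  C_0 = \frac{\ell+4}{\zeta} + 20.
  \]
  Let $G \neq 1$ and $a = a(G)$. Call a section $S$ of $G$ \emph{large}
  if $\dim S \geq \dim G - C_0a$. It suffices to find a large section
  with $a(S) \leq (1-\eta)a$, for then $\dim G \leq (C_0/\eta)a$ follows
  by induction on $|G|$. For a contradiction, assume that
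  $a(S) > (1-\eta)a$ for all large sections $S$.

  \smallskip\noindent\textit{Step 1: a small module.}
  Let $M$ be a maximal abelian normal subgroup of $G$ and $S = G/M$.
  Then $S$ acts faithfully on $M$ and $\dim M \leq a$.
  Lemma~\ref{lem:normal} gives $X \trianglelefteq S$ of dimension $4a$
  and length at most $\ell$ on $M$.

  Suppose that $\dim M(x-1) > \zeta a$ for some $x \in X$. The group
  $\cen_S(x)$ has codimension at most $4a$ and acts on $M/M(x-1)$. The
  kernel $N$ of this action is trivial on all
  $M(x-1)^i/M(x-1)^{i+1}$. So $N$ has class less than $\ell$, and
  $\dim N \leq \ell a$. We replace $(S,M)$ by
  $(\cen_S(x)/N,\,M/M(x-1))$ and choose $X$ anew.

  Each replacement lowers $\dim M$ by more than $\zeta a$, so there are
  fewer than $1/\zeta$ of them. Throughout,
  $\dim S \geq \dim G - (C_0-19)a$, so that Lemma~\ref{lem:normal}
  remains applicable. At the end $\dim M(x-1) \leq \zeta a$ for all
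  $x \in X$. Take $U \leq W$ from Lemma~\ref{lem:compress} and put
  $V = M/W \oplus U$. Then $\dim V \leq 4\ell\zeta a = \eta a$. The
  normal subgroup $\cen_X(V)$ of $S$ has length at most $3$ on $M$ and
  hence dimension at most $2a$. We factor it out. Now $X$ acts
  faithfully on the $S$-module $V$ with length at most $\ell$, and
  \[
  2a \leq \dim X \leq 4a, \qquad \dim S \geq \dim G - (C_0-17)a.
  \]

  \smallskip\noindent\textit{Step 2: a split section.}
  Since $a(X) \leq a$, Lemma~\ref{lem:breadth} gives $y \in X$ with
  $\dim X/\cen_X(y) \geq a/(4\ell)$. Put $K = \cen_S(y)$, so that
  $\dim S/K \leq 4a$. Let $V_i = V\Delta_X^i$,
  $\bar V = \bigoplus_i V_i/V_{i+1}$ and
  \[
  X_j = \{x \in X \mid V_i(x-1) \subseteq V_{i+j} \text{ for all } i\}.
  \]
  Then $X_1 = X$, $X_\ell = 1$, and $x \mapsto x-1$ embeds each
  $X_j/X_{j+1}$ into the $S$-module $\End(\bar V)$. For some $j$ the
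  group $A = X_j/Y$, where $Y = (K \cap X_j)X_{j+1}$, has dimension at
  least $a/(4\ell^2)$. We have
  \[
  KX_j/Y \cong \bar K \ltimes A, \qquad \bar K = K/(K \cap X_j).
  \]
  Here $\dim \bar K \geq \dim S - 8a$, so $\bar K$ is large. Moreover,
  $\bar K$ acts on $\bar V$, and $A$ is a section of the
  $\bar K$-module $\End(\bar V)$.

  \smallskip\noindent\textit{Step 3: the contradiction.}
  By Thompson's result, $\bar K$ has a subgroup $H$ of class at most $2$
  with $\dim H/H' > (1-\eta)a$. By Lemma~\ref{lem:short}, some
  $H_0 \leq H$ of codimension at most $\eta a$ has length at most $3$ on
  $\bar V$. Then $H_0$ has length at most $5$ on $\End(\bar V)$ and on
  $A$. So one of the factors $B = A\Delta_{H_0}^i/A\Delta_{H_0}^{i+1}$
  has dimension at least $a/(20\ell^2) > 2\eta a$. Now
  $H_0/H_0' \times B$ is an abelian section of $G$ of dimension greater
  than $a$, which is impossible.
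\end{proof}

\begin{cor}\label{cor:qual}
  For every $\eps > 0$ there is $c(\eps) \in \N$ such that every
  $p$-group $G$ has a characteristic subgroup of class at most $c(\eps)$
  and codimension at most $\eps \dim G$.
\end{cor}

\begin{proof}
  Let $N$ be a characteristic subgroup of class at most $c$ and
  codimension $m > \eps\dim G$. The group $G/N$ acts on
  $\bigoplus_j \gamma_j(N)/\gamma_{j+1}(N)$. By
  Theorem~\ref{thm:section} and Lemma~\ref{lem:cheap}, with
  $D = \lceil 384/(\kappa\eps) \rceil$, it has a subgroup of class at
  most $2$ and dimension at least $\kappa m/2$ which has length at most
  $D^2$ on this module. The preimage in $G$ has class at most $2+cD^2$.
  Corollary~\ref{cor:char}(a), with $\eta = \kappa/4$, yields a
  characteristic subgroup of codimension at most $(1-\kappa/4)m$ whose
  class is bounded in terms of $c$ and $\eps$. Starting from $N=1$, we
  reach the goal in a number of steps bounded in terms of $\eps$.
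\end{proof}

\section{Optimal weightings and the main theorem}\label{sec:main}

Fix $k \in \N$ and a $p$-group $G$ with $g := \dim \gamma_k(G) > 0$. For
parameters $0 < \alpha \leq 1/8$ and $R \geq 4k^2$, put
\[
\chi(t) = (1+t)^{-\alpha}\max\{1-t/R,\,0\}^2, \qquad
\lambda = \frac{g}{kR^{1+\alpha}}.
\]
The function $\chi$ is convex, non-increasing and continuously
differentiable. The \emph{energy} of a weighting of a subgroup of $G$ is
\[
\sum_i \chi(t_i) + \lambda \max_i t_i .
\]
By compactness it has a minimum $E = E(R)$. By
Proposition~\ref{pro:convex}, this is attained by an
$\Aut(G)$-invariant weighting $\omega$ of $G$, which we call
\emph{optimal}. We shall show that $E(R)$ decays like a power of $R$.
Until the end of the proof of Proposition~\ref{pro:key} we assume that
\begin{equation}\label{eq:standing}
  E \geq gR^{-\alpha}.
\end{equation}

Let $t_i$ be the weights of $\omega$, and put
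\[
m_i = \frac{\chi(t_i)}{1+t_i}, \qquad
f(t) = \bigl\lfloor \min\{1+t,R\}^{1/2} \bigr\rfloor.
\]
Then $m_i \leq m_if(t_i) \leq 1$. From $\sum \chi(t_i) \leq E$ we obtain
\begin{align}
  \#\{i \mid t_i \leq t\} &\leq 4E(1+t)^\alpha
  && \text{for } 0 \leq t \leq R/2, \label{eq:count}\\
  \sum_{t_i > t} m_if(t_i) &\leq E/\sqrt{t}
  && \text{for } t > 0. \label{eq:tail}
\end{align}
Commutation makes $L = \bigoplus_{t>0} L_t$, where $L_t = G_t/G_{t+}$,
into a graded Lie ring. The group $\Gamma = G/G_{0+}$ acts on $L$ by
graded automorphisms. We write $L_{\leq t}$ and $L_{>t}$ for the obvious
partial sums.

A \emph{refinement} of $\omega$ consists of a subgroup
$\Gamma_0 \leq \Gamma$ and a descending chain $(L^s)_{s \in \Z}$ of
graded additive subgroups, running from $L$ to $0$, such that
\[
[L^r,L^s] \subseteq L^{r+s} \quad\text{and}\quad
L^s\Delta_{\Gamma_0} \subseteq L^{s+1}.
\]
It attaches an integer $u_i$ to each weight $t_i$, as follows. For
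$t>0$, the indices with $t_i = t$ receive the value $s$ with
multiplicity $\dim (L^s \cap L_t)/(L^{s+1} \cap L_t)$. The indices with
$t_i=0$ receive the weights of the lower central weighting of
$\Gamma_0 \leq \Gamma$. Put $\|u\| = \max_i |u_i|$.

\begin{lem}\label{lem:variation}
  Every refinement satisfies
  $\sum_i m_iu_i \leq 7E\|u\|/(\alpha R)$.
\end{lem}

\begin{proof}
  Let $H$ be the preimage of $\Gamma_0$ in $G$, and let $1 \neq x \in H$.
  If $\omega(x)>0$, let $u(x)$ be the largest $s$ such that the image of
  $x$ in $L_{\omega(x)}$ lies in $L^s$. Otherwise let $u(x)$ be the
  largest $s$ such that the image of $x$ in $\Gamma$ lies in
  $\gamma_s(\Gamma_0)$. Put $u(1)=0$.

  For small $\theta>0$, the function $\omega + \theta u$ is a weighting
  of $H$. Indeed, it orders the elements lexicographically by
  $(\omega,u)$, so its upper level sets are subgroups. The commutator
  inequality persists where it was strict for $\omega$. Where it was an
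  equality between finite values, the definition of a refinement gives
  $u([x,y]) \geq u(x)+u(y)$. The new weights are $t_i + \theta u_i$, so
  optimality yields
  \begin{equation}\label{eq:first}
    \sum_i -\chi'(t_i)u_i \leq \lambda\|u\| \leq E\|u\|/R,
  \end{equation}
  where we used \eqref{eq:standing}. Comparing $\omega$ with its
  positive multiples, we also get
  $\sum_i -\chi'(t_i)t_i = \lambda\max_i t_i \leq E$.

  Write $-\chi'(t_i) = \alpha m_i + \rho_i$, where
  $\rho_i = (2/R)(1+t_i)^{-\alpha}\max\{1-t_i/R,0\}$. If
  $t_i \leq R/2$, then $\rho_i \leq 4\chi(t_i)/R$. Otherwise
  $\rho_i \leq -2\chi'(t_i)t_i/R$. Hence $\sum \rho_i \leq 6E/R$, and
  the claim follows from~\eqref{eq:first}.
\end{proof}

The next lemma is the point at which we use that $G/\gamma_k(G)$ has
class less than $k$.

\begin{lem}\label{lem:slow}
  For $c,B \in \N$ and $\eps>0$ there is $A = A(c,B,\eps) \in \N$,
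  independent of $G$, $p$, $k$, $\alpha$ and $R$, with the following
  property. Suppose that $\alpha \leq 1/(4c)$. Let $K$ be a subgroup of
  $\Gamma$, or a graded subring of $L$ contained in $L_{\leq B}$, of
  class at most $c$. Then some $K_0 \leq K$ of codimension at most
  $\eps E$ satisfies
  \[
  L_t\,\Delta_{K_0}^{Af(t)} = 0 \quad\text{for all } t>0.
  \]
\end{lem}

\begin{proof}
  For $j \geq 0$ with $4^j \leq R/2$, the $K$-module $L/L_{>4^j}$ has
  dimension at most $8E \cdot 2^{j/(2c)}$, by~\eqref{eq:count}. Let $N$
  be the graded ideal of $L$ formed by the images of the groups
  $\gamma_k(G) \cap G_t$. It is a $K$-module with
  $L\Delta_K^k \subseteq N$, and $\dim N \leq g \leq ER^{1/(2c)}$.

  Apply Lemma~\ref{lem:cheap} to each $L/L_{>4^j}$ with parameter
  $\lceil 2^{j/c}D \rceil$, and to $N$ with parameter
  $\lceil R^{1/(2c)}D \rceil$. The intersection $K_0$ of the resulting
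  subgroups has codimension at most
  \[
  \frac{32c(c+1)E}{D}\Bigl(1 + 8\sum_{j \geq 0} 2^{-j/(2c)}\Bigr).
  \]
  This is at most $\eps E$ for a suitable integer $D \geq 4(c+1)$
  depending only on $c$ and $\eps$. Put $F = (2D)^c$. Then $K_0$ has
  length at most $2^jF$ on $L/L_{>4^j}$, and length at most
  $k + F\sqrt R \leq (F+1)\sqrt R$ on $L$.

  Given $t$, take the least $j$ with $4^j \geq 2t$ and $2^j \geq 2BF$.
  Then $2^j \leq 4BF\sqrt{1+t}$. Suppose that $4^j \leq R/2$. The group
  $L_t\Delta_{K_0}^{2^jF}$ lies in $L_{>4^j}$, but involves only degrees
  at most $t + 2^jFB \leq 4^j$. So it is zero. If instead $4^j > R/2$,
  then $\sqrt R \leq 8BF\sqrt{1+t}$, and we use the bound for the length
  on $L$. In both cases $A = 16BF(F+1)$ is large enough.
\end{proof}

\begin{pro}\label{pro:key}
  There are absolute constants $\alpha \in (0,1/8]$ and $R_0 \geq 4$
  such that, if $R \geq R_0k^2$ and \eqref{eq:standing} holds, then at
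  most $E/2$ weights of an optimal weighting are less than $1$.
\end{pro}

\begin{proof}
  We first fix the constants, using $\kappa$, $c(\cdot)$ and
  $A(\cdot,\cdot,\cdot)$ from Theorem~\ref{thm:section},
  Corollary~\ref{cor:qual} and Lemma~\ref{lem:slow}. In this order, put
  \begin{gather*}
    A_1 = A(2,1,\kappa/8), \quad \eta = \frac{\kappa}{24A_1}, \quad
    B_1 = \lceil \eta^{-2} \rceil, \quad \mu = \frac{1}{4(1+B_1)^2},\\
    c_1 = c(\eta/16), \quad \eps = \frac{\mu\eta}{32c_1}, \quad
    c_2 = c(\eps/8), \quad B_2 = \lceil \eps^{-2} \rceil,\\
    B = (c_2+1)B_2, \quad A_2 = A(c_2,B,\eps), \quad
    T = \max\{B,(A_2/\eps)^2\}.
  \end{gather*}
  Note that $B_1 \leq B_2 \leq T$. Choose $\alpha \in (0,1/8]$ with
  $\alpha \leq 1/(4c_2)$ and $(1+2T)^\alpha \leq 2$. Finally, by
  Lemma~\ref{lem:variation}, we can choose $R_0 \geq 4T$ so large that,
  for $R \geq R_0k^2$, every refinement with
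  $\|u\| \leq (2A_1+c_1A_2)\sqrt R$ satisfies
  \begin{equation}\label{eq:small}
    \sum_i m_iu_i < \mu\eta E/8.
  \end{equation}
  For a contradiction, assume that more than $E/2$ weights are less
  than $1$.

  \smallskip\noindent\textit{Step 1: at least $\eta E$ weights lie in
  $(0,B_1]$.}
  Suppose not. Then $\dim\Gamma \geq E/4$. By
  Theorem~\ref{thm:section} and Lemma~\ref{lem:slow}, there is
  $\Gamma_0 \leq \Gamma$ of class at most $2$ and dimension at least
  $\kappa E/8$ such that $L_t\Delta_{\Gamma_0}^{A_1f(t)} = 0$ for all
  $t$. To an expression
  \[
  y(x_1-1)\cdots(x_q-1), \qquad y \in L_t,\ x_j \in \Gamma_0,\ q \geq 0,
  \]
  assign the value $q - A_1f(t)$. Let $L^s$ be spanned by the Lie
  products of one or more such expressions with total value at least
  $s$. If $x \in \Gamma_0$, then applying $x-1$ to such a product gives
  a sum of products in which at least one factor has been multiplied by
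  $x-1$. So $L^s\Delta_{\Gamma_0} \subseteq L^{s+1}$. Moreover $L^0 = 0$
  and $L_t \subseteq L^{-A_1f(t)}$. We have thus defined a refinement
  with $\|u\| \leq 2A_1\sqrt R$. As $m_i = 1$ for $t_i = 0$,
  inequality~\eqref{eq:tail} gives
  \[
  \sum_i m_iu_i \geq \frac{\kappa E}{8}
  - A_1\Bigl(\eta E + \frac{E}{\sqrt{B_1}}\Bigr) \geq A_1\eta E,
  \]
  contrary to \eqref{eq:small}.

  \smallskip\noindent\textit{Step 2: a subring of bounded class.}
  By~\eqref{eq:count}, the group $P = G_{0+}/G_{2T+}$ has dimension at
  most $8E$. By Corollary~\ref{cor:qual}, it has normal subgroups $N_1$
  and $N_2$ of class at most $c_1$ and $c_2$ and of codimension at most
  $\eta E/2$ and $\eps E$, respectively. Each $N \trianglelefteq P$
  determines a graded ideal of $L/L_{>2T}$ of the same codimension; let
  $J(N)$ be its preimage in $L$. Put $J^0 = L$ and
  $J^s = J(\gamma_s(N_1))$ for $s \geq 1$. Then
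  $[J^r,J^s] \subseteq J^{r+s}$, and $J^s = L_{>2T}$ for $s > c_1$.

  Let $K$ be the subring generated by the homogeneous elements of
  $J(N_2) \cap L_{\leq B_2}$. A Lie product of $c_2+1$ generators lies
  in $L_{>2T}$ and has degree at most $B$, so it vanishes. Thus $K$ has
  class at most $c_2$ and $K \subseteq L_{\leq B}$. Since
  $T + B \leq 2T$, the same reasoning shows that any $c_2+1$ generators,
  applied in succession, annihilate $L_{\leq T}$. Hence
  \begin{equation}\label{eq:stay}
    L_{\leq T}\,\Delta_K^q \subseteq L_{\leq 2T}
    \quad\text{for all } q \geq 0.
  \end{equation}
  Let $K_0 \leq K$ be given by Lemma~\ref{lem:slow}. Then
  $K_0 \cap L_{\leq B_2}$ has codimension at most $2\eps E$ in
  $L_{\leq B_2}$.

  \smallskip\noindent\textit{Step 3: a second refinement.}
  Put $e(t) = c_1$ for $t \leq T$ and $e(t) = c_1A_2f(t)$ for $t>T$. We
  use letters of two kinds:
  \begin{enumerate}
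  \item[(i)] homogeneous elements $x \in K_0 \cap J^s$, where
    $0 \leq s \leq c_1$, with value $s$;
  \item[(ii)] elements $y \in L_t$, with value $-e(t)$.
  \end{enumerate}
  Let $L^s$ be spanned by the Lie products of one or more letters with
  total value at least $s$. We claim that $L^{c_1+1} = 0$.

  A product of letters of kind (i) with total value greater than $c_1$
  lies in $K \cap L_{>2T} = 0$. Next consider $[y,x_1,\ldots,x_q]$, with
  $y \in L_t$ of kind (ii) and the $x_j$ of kind (i), and suppose that
  its total value is positive. If $t \leq T$, it lies in $L_{>2T}$ and
  vanishes by~\eqref{eq:stay}. If $t>T$, then $q > A_2f(t)$, and it
  vanishes by the choice of $K_0$. Finally, the Jacobi identity rewrites
  any product containing a letter of kind (ii) as a linear combination
  of Lie products of expressions $[y,x_1,\ldots,x_q]$, $q \geq 0$,
  without changing the total value. So any such product of positive
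  value vanishes. This proves the claim.

  Together with $\Gamma_0 = 1$, the chain $(L^s)$ is therefore a
  refinement with $\|u\| \leq c_1A_2\sqrt R$. For every $t>0$ it
  satisfies
  \[
  \sum_{t_i = t} u_i \geq \dim(K_0 \cap J^1 \cap L_t)
  - e(t)\dim L_t/(K_0 \cap L_t).
  \]
  By Steps 1 and 2, the group $K_0 \cap J^1 \cap L_{\leq B_1}$ has
  dimension at least $\eta E - \eta E/2 - 2\eps E \geq \eta E/4$, and
  $m_i \geq \mu$ for $t_i \leq B_1$. We estimate the negative terms
  separately for $t \leq B_2$, for $B_2 < t \leq T$ and for $t>T$,
  using~\eqref{eq:tail} in the last two ranges. This gives
  \[
  \sum_i m_iu_i \geq \frac{\mu\eta E}{4} - 2c_1\eps E
  - \frac{c_1E}{\sqrt{B_2}} - \frac{c_1A_2E}{\sqrt T}
  \geq \frac{\mu\eta E}{4} - 4c_1\eps E = \frac{\mu\eta E}{8},
  \]
  contrary to \eqref{eq:small}.
\end{proof}

The main result now follows by letting $R$ grow.

\begin{teo}\label{thm:main}
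  There is an absolute constant $C$ with the following property. Let $G$
  be a finite nilpotent group, $k \in \N$ and $\eps \in (0,1]$. Then $G$
  has a characteristic subgroup of class at most $(2k/\eps)^C$ and index
  at most $|\gamma_k(G)|^\eps$.
\end{teo}

\begin{proof}
  We may treat the Sylow subgroups separately, so let $G$ be a
  $p$-group. If $\gamma_k(G) = 1$, take $G$ itself. Otherwise we use the
  notation above, with $\alpha$ and $R_0$ from
  Proposition~\ref{pro:key}. Put $\sigma = (1+(2/3)^\alpha)/2$, so that
  $1/2 \leq 2^{-\alpha} \leq \sigma < 1$. We claim that
  \begin{equation}\label{eq:decay}
    E(2^jR_0k^2) \leq 2g\sigma^j \quad\text{for all } j \geq 0.
  \end{equation}

  By~\eqref{eq:GK}, some subgroup has class at most $k$ and codimension
  at most $g$. Its lower central weighting, multiplied by $R$, has
  energy at most $g + \lambda kR \leq 2g$. This settles the case $j=0$.

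  Suppose that \eqref{eq:decay} holds for $j$, and let $\omega$ be
  optimal for $R = 2^jR_0k^2$. Consider the energy of $2\omega$ for the
  parameter $2R$. Each term $\chi(t_i)$ is multiplied by
  $((1+t_i)/(1+2t_i))^\alpha$. This factor is at most $1$, and at most
  $(2/3)^\alpha$ if $t_i \geq 1$. The term $\lambda\max t_i$ is
  multiplied by $2^{-\alpha}$. If \eqref{eq:standing} holds, then
  Proposition~\ref{pro:key} gives $E(2R) \leq \sigma E(R)$. If it fails,
  then $E(2R) \leq E(R) < gR^{-\alpha} \leq 2g\sigma^{j+1}$. This
  proves~\eqref{eq:decay}.

  Take the least $j$ with $16\sigma^j \leq \eps$, and an optimal
  weighting $\omega$ for $R = 2^jR_0k^2$. The subgroup
  $G_1 = \{x \mid \omega(x) \geq 1\}$ is characteristic.
  Inequality~\eqref{eq:count}, which does not rely
  on~\eqref{eq:standing}, shows that its codimension is at most
  $8E \leq \eps g$. Its class is at most
  $\max t_i \leq E/\lambda \leq 2kR^2$. As $R$ is bounded by a fixed
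  power of $2k/\eps$, the theorem follows.
\end{proof}

\begin{cor}\label{cor:classc}
  Put $\beta = 1/C$. For every $c \in \N$, every finite nilpotent group
  $G$ has a characteristic subgroup of class at most $c$ and order at
  least $|G|^{1-2c^{-\beta}}$.
\end{cor}

\begin{proof}
  If $2c^{-\beta} \leq 1$, take $k=1$ and $\eps = 2c^{-\beta}$ in
  Theorem~\ref{thm:main}. Otherwise take the trivial subgroup.
\end{proof}

\begin{eje}
  The bound in Theorem~\ref{thm:main} has to grow at least linearly in
  $k$ and in $1/\eps$, even if the subgroup is not required to be
  normal. For $k$, consider a group of class $k-1$.

  Now let $\eps \leq 1/6$ and $n \geq 1/\eps$. Put
  $M = \F_p[z]/(z^n)$ and $G = (1+zM) \ltimes M$, a group of dimension
  $2n-1$. A subgroup $H$ of index at most $|G|^\eps$ has codimension at
  most $m = \lfloor 2\eps n \rfloor$. So it contains elements $v \in M$
  and $1+y \in 1+zM$ with $v \notin z^{m+1}M$ and $y \notin z^{m+2}M$.
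  Then $0 \neq vy^{j-1} \in \gamma_j(H)$ whenever $j(m+1) \leq n$. Hence
  $H$ has class at least $\lfloor 1/(3\eps) \rfloor$.
\end{eje}

Our proof gives a very large value for $C$. This suggests

\begin{que}
  Does every finite $p$-group $G$ have a subgroup of class $O(1/\eps)$
  and index at most $|G|^\eps$?
\end{que}

\section{Applications to other words}\label{sec:appl}

Among the problems that motivated~\cite{GK11} was that of bounding
$|G:G^p|$ in terms of the number of elements of order $p$. We obtain a
polynomial bound, for all powers of $p$, whose degree tends to $1$ as
$p$ grows.

\begin{pro}
  Let $p$ be odd, let $q>1$ be a power of $p$ and let $G$ be a finite
  $p$-group. The number of solutions of $x^q=1$ in $G$ is at least
  $|G:G^q|^\tau$, where $\tau = \max\{\kappa,\,1-2(p-2)^{-\beta}\}$.
\end{pro}

\begin{proof}
  By Theorem~\ref{thm:section} and Corollary~\ref{cor:classc}, the group
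  $G/G^q$ has a section of class at most $p-2$ and order at least
  $|G:G^q|^\tau$. So for $w = x^q[y_1,\ldots,y_{p-1}]$ there is a
  $w$-maximal subgroup $H \leq G$ with $|H:w(H)| \geq |G:G^q|^\tau$. For
  this word, $w(H)$ is central in every $w$-maximal $p$-group $H$; see
  \cite[Lemma~3.1 and Theorem~3.3]{GK11}. Hence $H$ has class less than
  $p$ and is regular. So $x^q=1$ has exactly $|H:H^q| \geq |H:w(H)|$
  solutions in $H$; see \cite[III, \S 10]{Hu67}.
\end{proof}

We turn to the derived series, written $\delta_0(G) = G$ and
$\delta_{k+1}(G) = \delta_k(G)'$. We need two facts about the Fitting
subgroup $\Fit(G)$ of a finite soluble group $G$. The theorem of P\'alfy
and Wolf gives $|G:\Fit(G)| \leq |\Fit(G)|^{9/4}$; see
\cite[\S 3]{MW93}. Guralnick and Robinson~\cite{GR06} proved that the
probability that two elements of $G$ commute is at most
$|G:\Fit(G)|^{-1/2}$. As this probability is at least $1/|G'|$, it
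follows that $|G:\Fit(G)| \leq |G'|^2$.

\begin{teo}\label{thm:soluble}
  There is an absolute constant $C_1$ with the following property. Let
  $G$ be a finite soluble group, $k \geq 0$ and $\eps \in (0,1]$. Then
  $G$ has a characteristic subgroup of derived length at most
  $C_1(k + \log_2(2/\eps))$ and index at most $|\delta_k(G)|^\eps$.
\end{teo}

\begin{proof}
  First let $k=0$. By Theorem~\ref{thm:main}, the group $\Fit(G)$ has a
  characteristic subgroup of absolutely bounded class and of order at
  least $|\Fit(G)|^{1/2} \geq |G|^{2/13}$. Factor it out and repeat.
  After $j$ steps the index is at most $|G|^{(11/13)^j}$.

  Next let $k=1$. By Theorem~\ref{thm:main}, the group $\Fit(G)$ has a
  characteristic subgroup $N$ of absolutely bounded class and of index
  at most $|G'|$. Then $|G/N| \leq |G'|^3$. Apply the case $k=0$ to
  $G/N$, with $\eps/3$ in place of $\eps$.

  Finally let $k \geq 2$. By the case $k=1$, the group $\delta_{k-1}(G)$
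  has a characteristic subgroup $N$ of absolutely bounded derived length
  and of index at most $|\delta_k(G)|$. Thus
  $|\delta_{k-1}(G/N)| \leq |\delta_k(G)|$, and we apply induction on
  $k$ to $G/N$.
\end{proof}

We close with a counterpart of~\eqref{eq:GK} for the derived words,
valid in all finite groups.

\begin{cor}
  Let $k \in \N$. Every finite group $G$ has a soluble subgroup of
  derived length at most $2C_1k$ and order at least
  $\br_{\delta_k}(G)$.
\end{cor}

\begin{proof}
  Choose $H \leq G$ minimal with
  $|H:\delta_k(H)| = \br_{\delta_k}(G)$. A proper supplement $M$ of
  $\delta_k(H)$ in $H$ would satisfy
  $|M:\delta_k(M)| \geq |H:\delta_k(H)|$. Hence
  $\delta_k(H) \leq \Phi(H)$, and $H$ is soluble. Apply
  Theorem~\ref{thm:soluble} to $H$ with $\eps = 1$.
\end{proof}

\end{document}
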